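# Non-backtracking walks and the diameter of Ramanujan graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the diameter of $d$-regular Ramanujan graphs on $n$ vertices, which Lubotzky, Phillips and Sarnak bounded by $2\log_{d-1}n+O(1)$. We show that their bound is attained up to an additive constant, by bipartite graphs for every $d\ge3$ and by explicit non-bipartite graphs when $d-1$ is a prime power. This disproves the upper bound $\frac43\log_{d-1}n$ expected by Nestoridi and Sarnak. Both constructions are controlled by the denominator of the Green's function of non-backtracking walk.

## 1 Introduction

A connected $d$-regular graph is *Ramanujan* when every adjacency eigenvalue other than $\pm d$ has absolute value at most $2\sqrt q$, where $q=d-1$. On such a graph with $n$ vertices, the non-backtracking walk (NBW), which never reverses its last step, can reach most vertices in about $\log_q n$ steps. We ask how many steps may be needed to reach the last one. Lubotzky, Phillips and Sarnak [13] proved in 1988 that the diameter is at most $2\log_q n+O(1)$, and we show that this is best possible. For every $d\ge3$ we construct arbitrarily large bipartite Ramanujan graphs of diameter greater than $2\log_q n-5$ (Theorem 2.3). When $q$ is a prime power, we construct non-bipartite ones of diameter at least $2\log_q n-16$, and also examples of logarithmic girth whose diameter is as close to $2\log_q n$ in ratio as we wish (Theorem 3.1). We do not obtain non-bipartite examples in the other degrees, and our results say nothing about vertex-transitive graphs.

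The quadratic equation (2.3) below also appears in the analysis of NBW by Fitzner and van der Hofstad [9]. They reduce its transition matrix to this equation, whose two roots give the Green's function and coalesce at the threshold $2\sqrt q$. We work with a related quadratic matrix polynomial for graphs in which some vertices lack an edge. Adding one more level of a tree at these vertices, over a suitable cover, then changes the associated quadratic form by non-negative terms only. We can therefore add $\log_q n$ levels without leaving the Ramanujan bound.

Random regular graphs have diameter $(1+o(1))\log_q n$ [3], and the typical distance in any Ramanujan graph is the same [12, 18]. The upper bound of [13] was extended to general spectral gaps in [5]. The largest diameter previously known to us is $(\frac43+o(1))\log_q n$, found by Sardari [18] among the graphs of [13]. Sardari and Zargar [19] obtained the same lower bound over function fields, with a conditional matching upper bound for Morgenstern's graphs. Nestoridi and Sarnak [17, Section 1] regarded the factor 2 as probably not optimal, and expected $\frac43\log_q n$ to bound the diameter of every Ramanujan graph. They consider only non-bipartite graphs, and Theorem 3.1 refutes the expectation in that setting.

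Several ingredients have precedents. Trees were glued to expanders in [1, 11], at the cost of exceeding the Ramanujan bound. Pairs of trees joined at their leaves appear in the computer searches of [8]. Our matrix polynomial is that of the Ihara–Bass formula [2], which was extended to quotients with cusps in [6]. The bipartite construction uses the covering theorem of Hall, Puder and Sawin [10], which builds on [14]. The non-bipartite one uses Morgenstern's Ramanujan diagrams [16], from which he cut finite concentrators in [15]. Joining cusps in pairs follows an idea of Buser, Burger and Dodziuk [4] for hyperbolic surfaces.

Section 2 develops the method and treats bipartite graphs. Section 3 treats non-bipartite graphs and the resulting distribution of distances.

## 2 NBW on graphs with roots

### 2.1 The setting

Throughout, $d\ge3$ and $q=d-1$. Functions are real-valued, and matrices are written in bold. A *graph with roots* is a finite simple graph $H$ in which every vertex has degree $d$ or $q$. The vertices of degree $q$ are its *roots*. Let $\mathbf A=\mathbf A_H$ be the adjacency matrix and $\mathbf R$ the diagonal matrix indicating the roots. For real $z$, define

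$$\mathbf M_z(H)=\mathbf I-z\mathbf A+qz^2(\mathbf I-\mathbf R).\tag{2.1}$$

Put $z_c=q^{-1/2}$, and let $\nu_\pm(H)$ be the number of negative eigenvalues of $\mathbf M_{\pm z_c}(H)$, counted with multiplicity.

We repeatedly use the following comparison. Suppose that $\mathbf M$ and $\mathbf M'$ are symmetric, that $F\mapsto f$ is linear, and that

$$\langle F,\mathbf M'F\rangle\ge\langle f,\mathbf Mf\rangle\qquad\text{for all }F.\tag{2.2}$$

Then $\mathbf M'$ has at most as many negative eigenvalues as $\mathbf M$. Indeed, a subspace on which $\mathbf M'$ is negative definite is mapped injectively to one on which $\mathbf M$ is negative definite.

### 2.2 The Green's function

Let $G$ be $d$-regular, so that $\mathbf R=0$, and let $\mathbf B_t(u,v)$ count the $t$-step NBWs from $u$ to $v$. Then $\mathbf B_0=\mathbf I$, $\mathbf B_1=\mathbf A$, $\mathbf B_2=\mathbf A^2-d\mathbf I$, and $\mathbf B_{t+1}=\mathbf A\mathbf B_t-q\mathbf B_{t-1}$ for $t\ge2$. Hence, for small $z$,

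$$\sum_{t\ge0}z^t\mathbf B_t=(1-z^2)\,\mathbf M_z(G)^{-1}.$$

On the eigenspace of $\mathbf A$ with eigenvalue $\theta$, the matrix $\mathbf M_z(G)$ acts as $(1-z\lambda_+)(1-z\lambda_-)$, where $\lambda_\pm=\lambda_\pm(\theta)$ solve

$$\lambda^2-\theta\lambda+q=0.\tag{2.3}$$

These are the dominant eigenvalues in [9], where $\theta$ is the Fourier symbol of the adjacency matrix. Both have modulus $\sqrt q$ when $|\theta|\le2\sqrt q$, and they coincide when $\theta=\pm2\sqrt q$.

The term $\mathbf R$ in (2.1) has the following origin. Imagine that the missing edge at a root leads into a ray with one way up and $q$ ways down at each level. The function $j\mapsto(qz)^j$, built from a solution of (2.3) with $\theta=qz+1/z$, solves the Green's function equation along this ray. Its effect at the root is to cancel the term $qz^2$. Lemma 3.6 makes this precise.

**Lemma 2.1 (Ramanujan criterion).** *Let $G$ be $d$-regular with $\nu_+(G)\le1$. If $G$ is bipartite, then it is Ramanujan. If $\nu_-(G)=0$, then it is Ramanujan and not bipartite.*

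*Proof.* Since $\mathbf M_{\pm z_c}(G)=2\mathbf I\mp z_c\mathbf A$, the number $\nu_+(G)$ counts the eigenvalues above $2\sqrt q$, and $\nu_-(G)$ counts those below $-2\sqrt q$. Each component contributes the eigenvalue $d>2\sqrt q$. So $G$ is connected and has no other eigenvalue above $2\sqrt q$. Both claims follow, because a bipartite graph has symmetric spectrum. ∎

The next lemma is classical (see [5, 13, 17]). We include it to display the constants.

**Lemma 2.2 (Diameter and volume).** *A Ramanujan graph on $n$ vertices has diameter at most $2\log_q n+3$. Every ball of integer radius $0\le t\le\log_q n$ in it has at least $q^t/6$ vertices.*

*Proof.* By (2.3), $S_t(\theta)=\lambda_+^t+\lambda_-^t$ is a polynomial of degree $t$ in $\theta$. Thus $S_t(\mathbf A)(u,v)=0$ when $\operatorname{dist}(u,v)>t$. We have $S_t(\pm d)=(\pm1)^t(q^t+1)$, and $|S_t|\le2q^{t/2}$ at all other eigenvalues.

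Let $\operatorname{dist}(u,v)=D\ge2$. In the non-bipartite case, take $t=D-1$ to get $0\ge(q^t+1)/n-2q^{t/2}$. In the bipartite case, take $t=D-2$ to get $0\ge2(q^t+1)/n-2q^{t/2}$. Either inequality gives the first claim.

For the second claim, $S_t(\mathbf A)\delta_u$ is supported on the ball of radius $t$ around $u$. It has sum $q^t+1$ and squared norm at most $4q^t+2(q^t+1)^2/n$. By Cauchy–Schwarz, the ball has at least $(4q^{-t}+2/n)^{-1}\ge q^t/6$ vertices. ∎

### 2.3 Bipartite graphs of large diameter

**Theorem 2.3 (Bipartite graphs).** *For all $d\ge3$ and $k\ge2$, there is a simple $d$-regular bipartite Ramanujan graph with*

$$n=2+2d(1+q+\dots+q^{k-1})$$

*vertices and diameter at least $2k+1$. In particular, its diameter exceeds $2\log_q n-5$.*

With Lemma 2.2, this shows that the largest diameter of a $d$-regular Ramanujan graph on at most $n$ vertices is $2\log_q n+O(1)$.

The proof has two steps. Lemma 2.5 gives an operation that moves two roots two steps further apart, multiplies the size by about $q$, and does not increase $\nu_+$. Lemma 2.6 supplies a graph on which to start iterating it.

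An *$s$-cover* of $H$ is a graph $H'$ with an $s$-to-one map $\pi\colon H'\to H$ that takes the neighbours of each vertex bijectively to the neighbours of its image. Its *new eigenvalues* are those of $\mathbf A_{H'}$ on the functions that sum to zero over each fibre.

**Theorem 2.4 (Hall, Puder and Sawin [10]).** *For every $s\ge2$, every finite connected loopless graph has an $s$-cover whose new eigenvalues are all at most the spectral radius of the universal covering tree.*

For a graph with roots, this tree is contained in the $d$-regular tree, so its spectral radius is at most $2\sqrt q$.

Let $s\in\{q,d\}$, and let $H'$ be an $s$-cover of a graph with roots $H$. For each root $\rho$ of $H$, add a vertex $\rho^+$ adjacent to the $s$ lifts of $\rho$. We call the resulting graph $H^+$ an *$s$-unfolding* of $H$. When $s=q$, its roots are the vertices $\rho^+$. When $s=d$, it is $d$-regular.

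**Lemma 2.5 (Unfolding).** *If all new eigenvalues of $H'$ are at most $2\sqrt q$, then $\nu_+(H^+)\le\nu_+(H)$.*

*Proof.* Given a function $F$ on $H^+$, write its restriction to $H'$ as $s^{-1/2}f\circ\pi+\phi$, where $\phi$ sums to zero over each fibre. The two terms lie in orthogonal invariant subspaces of $\mathbf A_{H'}$. The sum of $F$ over the lifts of $\rho$ is $\sqrt s\,f(\rho)$, and no vertex of $H'$ is a root of $H^+$. Therefore

$$\begin{aligned}\langle F,\mathbf M_z(H^+)F\rangle={}&\langle f,\mathbf M_z(H)f\rangle+\langle\phi,((1+qz^2)\mathbf I-z\mathbf A_{H'})\phi\rangle\\&+\sum_\rho\Big[qz^2f(\rho)^2-2z\sqrt s\,f(\rho)F(\rho^+)+c_sF(\rho^+)^2\Big],\end{aligned}$$

where $c_q=1$ and $c_d=1+qz^2$.

Take $z=z_c$. The term in $\phi$ is non-negative by assumption. For $s=q$, the bracket equals $(F(\rho^+)-z\sqrt q\,f(\rho))^2$. For $s=d$, it equals

$$\big(f(\rho)-\sqrt{d/q}\,F(\rho^+)\big)^2+(2-d/q)F(\rho^+)^2,$$

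which is non-negative because $d\le2q$. Now apply (2.2). ∎

**Lemma 2.6 (The initial graph).** *Let $H_1$ be $K_{d,d}$ with one edge $xy$ removed. Then $\nu_+(H_1)\le1$.*

*Proof.* On the hyperplane $\sum_v f(v)=0$, we have $\langle f,\mathbf A_{K_{d,d}}f\rangle\le0$. Hence, on this hyperplane,

$$\langle f,\mathbf M_{z_c}(H_1)f\rangle\ge2\|f\|^2-f(x)^2-f(y)^2+2z_cf(x)f(y)\ge0.\qquad∎$$

*Proof of Theorem 2.3.* Let $H$ be connected and bipartite with exactly two roots $x,y$, and let $H^+$ be an $s$-unfolding. It has $s|H|+2$ vertices. It is bipartite, since we can lift the colouring of $H$ and give $\rho^+$ the colour opposite to that of $\rho$. It is connected, since every vertex of $H'$ is joined by a path to a lift of $x$. Moreover,

$$\operatorname{dist}_{H^+}(x^+,y^+)=\operatorname{dist}_H(x,y)+2.$$

Indeed, the interior of a path from $x^+$ to $y^+$ projects to a walk from $x$ to $y$, and every such walk lifts.

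The graph $H_1$ has $2(1+q)$ vertices, and its roots are at distance 3. Let $H_{j+1}$ be a $q$-unfolding of $H_j$ formed with a cover from Theorem 2.4. By induction, $H_j$ has $2(1+q+\dots+q^j)$ vertices, its roots are at distance $2j+1$, and $\nu_+(H_j)\le1$.

Finally, let $G$ be a $d$-unfolding of $H_{k-1}$, again formed with a cover from Theorem 2.4. It is $d$-regular and bipartite, has the stated number of vertices, and contains two vertices at distance $2k+1$. By Lemmas 2.5 and 2.1, it is Ramanujan. Since $n<2dq^k/(q-1)\le6q^k$, we have $2k+1>2\log_q n-5$. ∎

## 3 NBW on quotients with cusps

Theorem 2.4 controls only one end of the spectrum, so it does not give non-bipartite examples. In this section we instead use arithmetic quotients of the tree, in which the unfolded trees are already present.

### 3.1 Setting

From now on, until Section 3.4, $q$ is a prime power.

**Theorem 3.1 (Non-bipartite graphs).** *For all integers $\ell>m\ge3$, there is an explicit simple $(q+1)$-regular non-bipartite Ramanujan graph with*

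$$n\le2q^{\ell+3m},\qquad\text{girth}\ge2m,\qquad\text{diameter}\ge2\ell+2m-2.$$

*In particular, its diameter is at least $2\log_q n-4m-4$.*

Taking $m=3$ and $\ell\to\infty$ gives diameter at least $2\log_q n-16$. Taking $2m\sim\varepsilon(\ell+3m)$ with $0<\varepsilon<\frac12$ gives girth at least $(\varepsilon-o(1))\log_q n$ and diameter at least $(2-2\varepsilon-o(1))\log_q n$.

We first find a graph with roots whose roots are far apart (Lemmas 3.3–3.5). We then bound its $\nu_\pm$ (Lemma 3.6) and supply the missing edges (Lemma 3.7).

**The tree.** We use standard facts from [20, Chapter II.1]. Let $\mathcal O=\mathbb F_q[T]$, $K=\mathbb F_q(T)$ and $K_\infty=\mathbb F_q((T^{-1}))$, with the degree function extended to $K_\infty$. The degree of a vector is the largest degree of its entries.

The group $\mathrm{PGL}_2(K_\infty)$ acts transitively on the vertices of its $(q+1)$-regular tree $\mathcal T$. Let $v_0$ be the vertex of the standard lattice. An element $g$ exchanges the two colour classes of $\mathcal T$ exactly when $\deg\det g$ is odd. If its eigenvalues have different degrees, then it translates along a line, by the difference of these degrees.

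For nonzero $\xi\in K_\infty^2$, define the height

$$h_\xi(gv_0)=-2\deg(g^{-1}\xi)-\deg\det g.$$

This depends only on the vertex $gv_0$, and

$$h_{g\xi}(gv)=h_\xi(v)-\deg\det g,\qquad h_{c\xi}=h_\xi-2\deg c\quad(c\in K_\infty^\times).\tag{3.1}$$

Since $\det(\xi,\eta)=\det g\cdot\det(g^{-1}\xi,g^{-1}\eta)$, linearly independent $\xi,\eta$ satisfy

$$h_\xi(v)+h_\eta(v)\le-2\deg\det(\xi,\eta)\qquad\text{for all }v.\tag{3.2}$$

A *cusp* is a point of $\mathbb P^1(K)$. We represent it by a vector $\xi\in\mathcal O^2$ with coprime entries, which is unique up to $\mathbb F_q^\times$. Choose $\sigma\in\mathrm{SL}_2(\mathcal O)$ with first column $\xi$. Each vertex can be written as

$$v(k,b)=\sigma\begin{pmatrix}T^k&b\\0&1\end{pmatrix}v_0,$$

where $k\in\mathbb Z$ is unique and $b\in K_\infty$ is unique modulo elements of degree at most $k$. This vertex has height $h_\xi=k$. It has one neighbour of height $k+1$ and $q$ neighbours of height $k-1$. The unipotent matrix

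$$u_\xi(a)=\sigma\begin{pmatrix}1&a\\0&1\end{pmatrix}\sigma^{-1}=\mathbf I+a\begin{pmatrix}-\xi_1\xi_2&\xi_1^2\\-\xi_2^2&\xi_1\xi_2\end{pmatrix}\tag{3.3}$$

maps $v(k,b)$ to $v(k,b+a)$. It therefore fixes $v$ exactly when $\deg a\le h_\xi(v)$.

**The spectral input.** For a group $\Gamma$ acting on $\mathcal T$ with finite vertex stabilizers $\Gamma_v$, let $L^2(\Gamma\backslash\mathcal T)$ be the space of invariant functions with

$$\|F\|^2=\sum_{v\in\Gamma\backslash\mathcal T}\frac{F(v)^2}{|\Gamma_v|}<\infty.$$

The adjacency operator $\mathbf A_{\mathcal T}$ is self-adjoint on this space. We write $\operatorname{vol}(\Gamma)=\|1\|^2$. Passing to a subgroup of finite index multiplies all inner products by the index. Let $\chi\colon\mathcal T\to\{\pm1\}$ be the colouring of $\mathcal T$.

**Theorem 3.2 (Morgenstern [16], using Drinfeld [7]).** *Let $N\in\mathcal O$ be non-constant, and let $\Gamma(N)$ be the kernel of $\mathrm{PGL}_2(\mathcal O)\to\mathrm{PGL}_2(\mathcal O/N)$. Then $\mathbf A_{\mathcal T}$ has norm at most $2\sqrt q$ on the orthogonal complement of $1$ and $\chi$ in $L^2(\Gamma(N)\backslash\mathcal T)$.*

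### 3.2 The group and its core

Let $\beta$ generate $\mathbb F_{q^m}^\times$. The order of $\beta^2$ exceeds $q^{m/2}-1$, so its minimal polynomial $P\in\mathcal O$ has degree $m$. Thus $P$ is irreducible and $T\equiv\beta^2$ modulo $P$. Let $Q\in\mathcal O$ be irreducible of degree $\ell$.

Let $\Lambda_0$ consist of the matrices in $\mathrm{GL}_2(\mathcal O)$ whose lower left entry is divisible by $T$, and put

$$w=\begin{pmatrix}0&-1\\T&0\end{pmatrix}.$$

Since $w$ normalizes $\Lambda_0$ and $w^2$ is scalar, the image $\Lambda$ of $\Lambda_0\cup\Lambda_0w$ in $\mathrm{PGL}_2(K)$ is a group. Let $\Gamma$ be the subgroup of elements that are scalar modulo $P$ and upper triangular modulo $Q$. It contains $\Gamma(TPQ)$ with finite index.

**Lemma 3.3 (The group).**

1. *$\operatorname{vol}(\Gamma)\le q^{3m}(q^\ell+1)$.*
2. *Some element of $\Gamma$ exchanges the colour classes.*
3. *Every nontrivial element of $\Gamma$ is either a translation of length at least $2m$, or equal to $u_\xi(a)$ for a cusp $\xi$ and some $a\in\mathcal O$.*

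*Proof.* (1) The quotient of $\mathcal T$ by $\mathrm{PGL}_2(\mathcal O)$ is a ray, with stabilizers of orders $q(q^2-1)$ and $(q-1)q^{j+1}$ for $j\ge1$ [20, II.1.6]. Its volume is $2/((q-1)^2(q+1))$. The image of $\Lambda_0$ has index $q+1$ in $\mathrm{PGL}_2(\mathcal O)$ and index 2 in $\Lambda$. Hence $\operatorname{vol}(\Lambda)=(q-1)^{-2}\le1$. Finally,

$$[\Lambda:\Gamma]\le|\mathrm{PGL}_2(\mathcal O/P)|\cdot|\mathbb P^1(\mathcal O/Q)|\le q^{3m}(q^\ell+1).$$

(2) The map $\mathrm{SL}_2(\mathcal O)\to\mathrm{SL}_2(\mathcal O/TPQ)$ is onto. So there is $g\in\mathrm{SL}_2(\mathcal O)$ congruent to $\mathbf I$ modulo $T$, to $\beta w^{-1}$ modulo $P$, and to $\operatorname{diag}(1,T)w^{-1}$ modulo $Q$. Then $gw$ lies in $\Gamma$ and has determinant $T$.

(3) Represent the element by $\gamma\in\Lambda_0\cup\Lambda_0w$. Matrices in $\Lambda_0w$ have determinant in $T\mathbb F_q^\times$ and trace divisible by $T$. Hence $\tau=(\operatorname{tr}\gamma)^2/\det\gamma$ lies in $\mathcal O$. Since $\gamma$ is scalar modulo $P$, its discriminant $(\operatorname{tr}\gamma)^2-4\det\gamma$ is divisible by $P^2$. So $P^2$ divides $\tau-4$.

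If $\tau\ne4$, then $\deg\tau\ge2m$. The eigenvalues of $\gamma$ then have degrees $\deg\operatorname{tr}\gamma$ and $\deg\det\gamma-\deg\operatorname{tr}\gamma$, so $\gamma$ translates by $\deg\tau$.

Suppose that $\tau=4$. For odd $q$, the determinant is a square, so it lies in $\mathbb F_q^\times$. For even $q$, we have $\gamma=\left(\begin{smallmatrix}a&b\\c&a\end{smallmatrix}\right)$ with $P\mid b$ and $P\mid c$. The derivative of $\det\gamma=a^2+bc$ is then divisible by $P$, which again forces $\det\gamma\in\mathbb F_q^\times$. In both cases $\gamma$ has a double eigenvalue in $\mathbb F_q^\times$. After scaling, it is a unipotent element of $\mathrm{SL}_2(\mathcal O)$, and hence has the form (3.3). ∎

By (3.3), $u_\xi(a)$ belongs to $\Gamma$ exactly when $P\mid a$ and $TQ\mid a\xi_2^2$. Equivalently, $a$ is a multiple of

$$W_\xi=\frac{TPQ}{\gcd(TQ,\xi_2)}.$$

Let $U_\xi$ be the group of these elements, and put $\bar h_\xi=h_\xi-\deg W_\xi$. The stabilizer of $v$ in $U_\xi$ is trivial when $\bar h_\xi(v)<0$, and has order $q^{\bar h_\xi(v)+1}$ otherwise.

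We say that $\xi$ has *type $\infty$* if $Q\mid\xi_2$, and *type $0$* otherwise. Elements of $\Gamma$ are upper triangular modulo $Q$, so they preserve the type.

**Lemma 3.4 (Separation of cusps).** *For $\gamma\in\Gamma$, we have $\bar h_{\gamma\xi}(\gamma v)=\bar h_\xi(v)$. For distinct cusps $\xi,\eta$ and every vertex $v$,*

$$\bar h_\xi(v)+\bar h_\eta(v)\le\begin{cases}-2m-2\ell&\text{if $\xi$ and $\eta$ have the same type},\\-2m-\ell&\text{otherwise}.\end{cases}\tag{3.4}$$

*Proof.* By (3.1), the functions $\bar h_{\gamma\xi}\circ\gamma$ and $\bar h_\xi$ differ by a constant. Since $\gamma U_\xi\gamma^{-1}=U_{\gamma\xi}$, they are non-negative on the same set. So they are equal.

For (3.4), note that $\deg W_\xi\ge m$ always, and $\deg W_\xi\ge m+\ell$ for type 0. If both cusps have type $\infty$, then $Q$ divides $\det(\xi,\eta)$. In each case, (3.2) gives the claim. ∎

Call $v$ *free* if $\bar h_\xi(v)<0$ for every cusp $\xi$. By Lemma 3.3(3), these are exactly the vertices with trivial stabilizer in $\Gamma$. The *core* $X$ is the quotient by $\Gamma$ of the forest spanned by the free vertices.

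**Lemma 3.5 (The core).** *The core is a graph with roots. It has at most $q^{3m}(q^\ell+1)$ vertices and girth at least $2m$. Its roots $\rho_\xi$ correspond bijectively to the $\Gamma$-orbits of cusps, and at least $q^m+1$ of them have type $\infty$. A path in $X$ between distinct roots has length at least $\ell+2m-2$, and at least $2\ell+2m-2$ if they have the same type.*

*Proof.* The bound on the size follows from Lemma 3.3(1). By Lemma 3.3(3), no element of $\Gamma$ reverses an edge, so the forest is a covering of $X$. A cycle of length $t\ge1$ in $X$, traversed periodically, lifts to a line that some element of $\Gamma$ shifts by $t$. Hence $t\ge2m$. In particular, $X$ is simple.

By (3.4), the sets $\{\bar h_\xi\ge-1\}$ are pairwise disjoint, and vertices with $\bar h_\xi\in\{-1,-2\}$ are free. Every element of $K_\infty$ is the sum of a multiple of $W_\xi$ and an element of degree less than $\deg W_\xi$. Therefore

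$$U_\xi\text{ acts transitively on }\{\bar h_\xi=j\}\quad\text{for each }j\ge-1.\tag{3.5}$$

The level $\{\bar h_\xi=-1\}$ thus projects to a single vertex $\rho_\xi$, of degree $q$. Distinct orbits of cusps give distinct vertices, by disjointness and Lemma 3.4. Every other free vertex has only free neighbours, so it has degree $d$.

The group $\Gamma$ acts trivially on $\mathbb P^1(\mathcal O/P)$. Each of the $q^m+1$ points of this line is the reduction of a cusp of type $\infty$, because $\mathrm{SL}_2(\mathcal O)\to\mathrm{SL}_2(\mathcal O/PQ)$ is onto. This gives the number of roots.

Finally, a path between distinct roots lifts to a path from some $v$ with $\bar h_\xi(v)=-1$ to some $v'$ with $\bar h_\eta(v')=-1$. Here $\xi\ne\eta$ have the types of the two roots. Since $\bar h_\eta$ changes by one at each step, the length is at least $-1-\bar h_\eta(v)$. Now apply (3.4) at $v$. ∎

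### 3.3 Closing the cusps

**Lemma 3.6 (The Green's function of the core).** *We have $\nu_+(X)\le1$ and $\nu_-(X)=0$.*

*Proof.* Let $\Gamma^0$ be the subgroup of $\Gamma$ that preserves the colours. By Lemma 3.3(2), every function in $L^2(\Gamma\backslash\mathcal T)$ is orthogonal to $\chi$ in $L^2(\Gamma^0\backslash\mathcal T)$, and hence in $L^2(\Gamma(TPQ)\backslash\mathcal T)$. By Theorem 3.2, $\mathbf A_{\mathcal T}$ therefore has norm at most $2\sqrt q$ on the orthogonal complement of the constants in $L^2(\Gamma\backslash\mathcal T)$.

Fix $0<|z|<z_c$, and put $\mathbf L_z=(1+qz^2)\mathbf I-z\mathbf A_{\mathcal T}$. This operator is non-negative on that complement. On the constants it equals $(1-z)(1-qz)$, which is positive when $z<0$.

Given $f$ on $X$, define a $\Gamma$-invariant function $F$ on $\mathcal T$ as follows. On free vertices, $F$ is the lift of $f$. On the others,

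$$F(v)=(qz)^jf(\rho_\xi)\qquad\text{when }\bar h_\xi(v)=j-1,\quad j\ge1.$$

By (3.5), each root and each $j\ge1$ give one orbit, whose stabilizers have order $q^j$. This orbit contributes $(qz^2)^jf(\rho_\xi)^2$ to $\|F\|^2$. So $F$ is square integrable.

At a vertex that is not free, $\mathbf L_zF=0$, because

$$(1+qz^2)(qz)^j=z\big[(qz)^{j+1}+q(qz)^{j-1}\big].$$

At a lift of a root $\rho$,

$$\mathbf L_zF=(1+qz^2)f(\rho)-z\big[(\mathbf A_Xf)(\rho)+qzf(\rho)\big]=(\mathbf M_z(X)f)(\rho).$$

At the remaining free vertices, $\mathbf L_zF$ equals $\mathbf M_z(X)f$ by definition. Consequently,

$$\langle f,\mathbf M_z(X)f\rangle=\langle F,\mathbf L_zF\rangle.$$

The right side is non-negative when $z<0$, and also when $z>0$ and $\langle F,1\rangle=0$. The latter is one linear condition on $f$. Thus $\mathbf M_z(X)$ has no negative eigenvalue for $-z_c<z<0$, and at most one for $0<z<z_c$. Both bounds persist as $z\to\pm z_c$, by continuity of the eigenvalues. ∎

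**Lemma 3.7 (Closing).** *Partition the roots of a graph with roots $H$ into non-adjacent pairs and sets of size $d$. Join each pair by an edge, and join each set of size $d$ to a new vertex. The resulting $d$-regular graph $G$ satisfies $\nu_\pm(G)\le\nu_\pm(H)$.*

*Proof.* Let $z=\pm z_c$, let $F$ be a function on $G$, and let $f$ be its restriction to $H$. The difference $\langle F,\mathbf M_z(G)F\rangle-\langle f,\mathbf M_z(H)f\rangle$ is a sum over the parts of the partition. A pair $\{\rho,\rho'\}$ contributes

$$f(\rho)^2+f(\rho')^2-2zf(\rho)f(\rho')\ge0.$$

A set $S$ joined to a new vertex $o$ contributes

$$\sum_{\rho\in S}\big(f(\rho)-zF(o)\big)^2+(2-d/q)F(o)^2\ge0.$$

The claim follows from (2.2). ∎

*Proof of Theorem 3.1.* By Lemma 3.5, the core has at least $q^m+1\ge d+4$ roots of type $\infty$, and no two roots are adjacent. Choose four roots of type $\infty$ and form the pairs $\{x,x'\}$ and $\{y,y'\}$.

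If the total number of roots is even, pair the remaining ones arbitrarily. If it is odd, then $d$ is odd, since the degrees in $X$ have even sum. In that case, put $d$ of the remaining roots in one set and pair the rest.

Let $G$ be the graph of Lemma 3.7. By Lemmas 3.6, 3.7 and 2.1, it is Ramanujan and not bipartite. It has at most $q^{3m}(q^\ell+1)+1\le2q^{\ell+3m}$ vertices. A cycle that uses a new edge contains a path of $X$ between distinct roots, so its length is at least $\ell+2m-2$. Hence $G$ has girth at least $2m$.

Consider a shortest path in $G$ from $\{x,x'\}$ to $\{y,y'\}$. Its first and last edges belong to $X$. If all its edges belong to $X$, then Lemma 3.5 shows that its length is at least $2\ell+2m-2$. Otherwise, its maximal initial and final segments in $X$ are edge-disjoint, and each joins two distinct roots. Its length is then at least $2(\ell+2m-2)\ge2\ell+2m-2$.

The last assertion of the theorem follows from $2\log_q n\le2\ell+6m+2$. ∎

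### 3.4 The distribution of distances

Nestoridi and Sarnak [17] proved that, in a non-bipartite Ramanujan graph, at most $4nq^{-r}$ vertices lie at distance greater than $\log_q n+r$ from a given vertex. Our graphs show that this has the correct order throughout its range.

**Corollary 3.8 (Distant vertices).** *Consider a graph from Theorem 2.3 and put $C=5$, or a graph from Theorem 3.1 with $m=3$ and put $C=16$. It has a vertex $x$ with the following property. For every $0\le r\le\log_q n-C-1$, at least*

$$\tfrac16\,q^{-C-2}\,nq^{-r}$$

*vertices are at distance greater than $\log_q n+r$ from $x$. In particular, NBW started at $x$ cannot reach any of them by that time.*

*Proof.* Choose $x,y$ at distance at least $2\log_q n-C$, and put $t=\lfloor\log_q n-r-C-1\rfloor$. Every vertex within distance $t$ of $y$ is at distance greater than $\log_q n+r$ from $x$. By Lemma 2.2, there are at least $q^t/6$ such vertices. ∎

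## References

[1] N. Alon, S. Ganguly and N. Srivastava. High-girth near-Ramanujan graphs with localized eigenvectors. *Israel J. Math.* **246** (2021).

[2] H. Bass. The Ihara–Selberg zeta function of a tree lattice. *Internat. J. Math.* **3** (1992), 717–797.

[3] B. Bollobás and W. Fernandez de la Vega. The diameter of random regular graphs. *Combinatorica* **2** (1982), 125–134.

[4] P. Buser, M. Burger and J. Dodziuk. Riemann surfaces of large genus and large $\lambda_1$. In *Geometry and Analysis on Manifolds*, Lecture Notes in Math. **1339**, Springer (1988), 54–63.

[5] F. Chung, V. Faber and T. Manteuffel. An upper bound on the diameter of a graph from eigenvalues associated with its Laplacian. *SIAM J. Discrete Math.* **7** (1994), 443–457.

[6] A. Deitmar and M.-H. Kang. Tree-lattice zeta functions and class numbers. *Michigan Math. J.* **67** (2018).

[7] V. Drinfeld. Proof of the Petersson conjecture for GL(2) over a global field of characteristic $p$. *Funct. Anal. Appl.* **22** (1988), 28–43.

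[8] G. Exoo, T. Kolokolnikov, J. Janssen and T. Salamon. Attainable bounds for algebraic connectivity and maximally connected regular graphs. *J. Graph Theory* (2024).

[9] R. Fitzner and R. van der Hofstad. Non-backtracking random walk. *J. Stat. Phys.* **150** (2013), 264–284.

[10] C. Hall, D. Puder and W. Sawin. Ramanujan coverings of graphs. *Adv. Math.* **323** (2018), 367–410.

[11] N. Kahale. Eigenvalues and expansion of regular graphs. *J. ACM* **42** (1995), 1091–1106.

[12] E. Lubetzky and Y. Peres. Cutoff on all Ramanujan graphs. *Geom. Funct. Anal.* **26** (2016), 1190–1216.

[13] A. Lubotzky, R. Phillips and P. Sarnak. Ramanujan graphs. *Combinatorica* **8** (1988), 261–277.

[14] A. Marcus, D. Spielman and N. Srivastava. Interlacing families I: Bipartite Ramanujan graphs of all degrees. *Ann. of Math.* **182** (2015), 307–325.

[15] M. Morgenstern. Natural bounded concentrators. *Combinatorica* **15** (1995), 111–122.

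[16] M. Morgenstern. Ramanujan diagrams. *SIAM J. Discrete Math.* **7** (1994), 560–570.

[17] E. Nestoridi and P. Sarnak. Bounded cutoff window for the non-backtracking random walk on Ramanujan graphs. *Combinatorica* **43** (2023); arXiv:2103.15176.

[18] N. T. Sardari. Diameter of Ramanujan graphs and random Cayley graphs. *Combinatorica* **39** (2019), 427–446.

[19] N. T. Sardari and M. Zargar. Ramanujan graphs and exponential sums over function fields. *J. Number Theory* **217** (2020).

[20] J.-P. Serre. *Trees*. Springer (1980).
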